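# Short proofs of Hamilton's pinching theorem and of initial stability for the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give short, independent proofs of the two main theorems of Deruelle, Schulze and Simon (arXiv:2203.15313). The first says that a complete noncompact Ricci-pinched three-manifold is flat. We deduce it from the second variation of a single branched sphere, without Ricci flow and without any assumption on curvature bounds or volume growth. The second is an exponential stability estimate for Ricci flows coming out of a metric space. We deduce it from a blow-up argument and one weighted energy inequality.

## 1. Results and earlier work

### 1.1. Pinching

**Theorem A.** *Let $(M^3,g)$ be complete, connected and noncompact, with $\operatorname{Ric}\ge\varepsilon Rg\ge0$ for some $\varepsilon>0$. Then $g$ is flat.*

Under the extra assumption of bounded curvature this is [DSS, Theorem 1.3]. That statement also records the compact case, which is quoted there from Hamilton [H1]. Chen and Zhu [ChZ] had treated bounded nonnegative sectional curvature. Lee and Topping [LT] removed the curvature bound from [DSS].

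Every complete proof known to me has three stages.

1. Construct an immortal pinched Ricci flow with curvature at most $C/t$ (Lott [Lo]; [LT]).
2. Use the flow to reduce to Euclidean volume growth ([Lo], or the lifting method of [DLSST]).
3. Treat Euclidean volume growth [DSS].

Stage 3 has been simplified by inverse mean curvature flow [HK], by potential theory [BMOP, BLOP, CXZ], and by a more direct flow argument [DSS2]. The arguments that avoid Ricci flow need an extra hypothesis, such as superquadratic volume growth. One obstacle is that level sets in a collapsed manifold can be tori.

**What is new.** Section 2 replaces all three stages by one isoperimetric problem for *maps* of $S^2$. The genus is then zero by definition, so collapsing needs no separate treatment.

The use of Gauss–Bonnet in an isoperimetric second variation follows Bavard–Pansu [BP] and Bray [Br]. Its combination with pinching is due to Huisken and Koerber [HK]. The variational setting goes back to Wente [We] and Brezis–Coron [BC]; see also [CZ]. The conformal change in Lemma 2 is in the spirit of Hochard [Ho].

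### 1.2. Stability

Write $\delta$ for the Euclidean metric and $\mathbb B_r$ for the Euclidean ball of radius $r$ about $0$.

**Theorem B.** *For every $n$ and $\beta\in(0,1)$ there is $\varepsilon_0(n,\beta)>0$ with the following property. Let $(M_i^n,g_i(t))_{0<t<T}$, $i=1,2$, be Ricci flows, not necessarily complete, with $|\mathrm{Rm}|\le c_0/t$ and $\operatorname{Ric}\ge-g_i(t)$. Suppose that open sets $U_i\Subset M_i$ are identified homeomorphically with one metric space $(U,d)$, on which*
$$d-c_0\sqrt t\le d_{g_i(t)}\le e^t d. \tag{1}$$
*Suppose that all tangent cones of $(U,d)$ are $\mathbb R^n$. Let $D$ be a $(1+\varepsilon_0)$-bi-Lipschitz map from a neighbourhood of $x_0\in U$ into $\mathbb R^n$, with $D(x_0)=0$.*

*Then there are $r_0\in(0,1)$, positive constants $T_0,c,C,C_k$, and smooth maps $F_i:B_d(x_0,9r_0)\times(0,T_0]\to\mathbb R^n$ with these properties.*

*(i) $\partial_tF_i=\Delta_{g_i(t)}F_i$ and $|F_i(t)-D|\le C\sqrt t$.*

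*(ii) $F_i(t)$ is a diffeomorphism onto an open set containing $\mathbb B_{8r_0}$, and it is $(1+\beta)$-bi-Lipschitz for $d_{g_i(t)}$ on $B_d(x_0,2r_0)$. The metrics $\tilde g_i(t)=F_i(t)_*g_i(t)$ solve the $\delta$-Ricci–DeTurck flow and satisfy $(1+\beta)^{-1}\delta\le\tilde g_i\le(1+\beta)\delta$. Their distance functions converge to $D_*d$ uniformly on $\mathbb B_{r_0}$ as $t\to0$.*

*(iii) $|\partial^k(\tilde g_1-\tilde g_2)|\le C_ke^{-c/t}$ on $\mathbb B_{r_0}\times(0,T_0]$ for every $k\ge0$.*

This is [DSS, Theorem 1.2], where $D$ is also required to consist of distance coordinates. There the prefactor in (iii) is absorbed into the exponential. As in their interpolation argument, this is done for $t$ small depending on $k$. I know of no other proof of this local theorem. Flower [Fl] proves a related uniqueness theorem for complete flows with a lower sectional curvature bound.

**What is new.** The proof in [DSS] imports the gauges from [DSS0], corrects one of them by adjustment maps, and restarts it at a sequence of times. It then uses an induction on decay rates, Moser iteration and Aronson's heat kernel bounds.

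Section 3 shows that no correction is needed, because the two gauges have the same blow-ups. The same observation proves that they are diffeomorphisms. Exponential decay then follows in one step, by combining the energy density of [DSS0, Lemma 6.1] with a Davies–Gaffney weight [Da]. No result of [DSS] or [DSS0] is assumed.

## 2. Proof of Theorem A

### 2.1. Standard tools

Let $N$ be a closed Riemannian manifold, isometrically embedded in some $\mathbb R^k$, with nearest point projection $\Pi$. Let $\omega$ be a smooth 2-form on $N$, extended to a compactly supported form on $\mathbb R^k$. For $u\in W^{1,2}(S^2,N)$ put
$$A(u)=\int|u_x\wedge u_y|,\qquad E(u)=\frac12\int|du|^2,\qquad V(u)=\int u^*\omega .$$
These functionals are continuous, and invariant under orientation-preserving conformal maps of $S^2$. We have $|V|\le CA$ and $A\le E$. Equality $A(u)=E(u)$ holds exactly when $u$ is weakly conformal.

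We quote four facts.

**(T1)** [SU, §4] Smooth maps are dense in $W^{1,2}(S^2,N)$.

**(T2)** [CLMS] On $\mathbb R^2$, if $f$ is bounded and $dp,dq\in L^2$, then
$$\Big|\int f\,dp\wedge dq\Big|\le C\,[f]_{\rm BMO}\,\|dp\|_2\,\|dq\|_2 .$$
Here $[f]_{\rm BMO}$ is the supremum of the mean oscillation of $f$ over discs.

**(T3)** For $\kappa\in\mathbb R$, every critical point of $E-\kappa V$ in $W^{1,2}(S^2,N)$ is continuous [Ri, Theorem I.2], and hence smooth by classical regularity. If it is nonconstant, its differential has finitely many zeros [HW].

**(T4)** [CC, Theorem 6.33] Let $M^n$ be complete with $\operatorname{Ric}\ge0$, and let $o\in M$ and $r>0$. There is a smooth $\zeta:M\to[0,1]$, equal to $1$ on $B_r(o)$ and supported in $B_{2r}(o)$, with $|\nabla\zeta|^2+|\Delta\zeta|\le C(n)r^{-2}$.

### 2.2. The comparison profile

Suppose that $M$ is not flat. We may assume it is oriented, by passing to a double cover. Since Ricci-flat three-manifolds are flat, $R(o)>0$ at some point $o$. Taking a trace there gives $\varepsilon\le1/3$.

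Put $\sigma=\varepsilon/4$ and define
$$G(s)=\int_0^s\frac{\sqrt\tau}{4\sqrt\pi\,(1-\tau^\sigma)}\,d\tau\quad(0\le s<1),\qquad G(s)=\infty\quad(s\ge1).$$
On $[0,1)$ this function is strictly increasing and convex. It tends to $\infty$ as $s\to1$. As $s\to0$ it is asymptotic to $s^{3/2}/(6\sqrt\pi)$, the volume of a Euclidean ball with boundary area $s$.

A geodesic ball $B$ of small radius $\rho$ about $o$ satisfies
$$|B|=\tfrac43\pi\rho^3\Big(1-\tfrac{R(o)}{30}\rho^2+o(\rho^2)\Big),\qquad |\partial B|=4\pi\rho^2\Big(1-\tfrac{R(o)}{18}\rho^2+o(\rho^2)\Big).$$
We can therefore fix such a ball with $|B|>|\partial B|^{3/2}/(6\sqrt\pi)$. This inequality and the pinching condition are scale invariant. After multiplying $g$ by a small constant, we have
$$|B|>G(|\partial B|). \tag{2}$$

### 2.3. A maximizing sphere

**Lemma 1.** *Let $N,\omega$ be as in §2.1, and suppose that $V>G(A)$ for some smooth map $S^2\to N$. Then there are a smooth weakly conformal map $u:S^2\to N$, whose differential has finitely many zeros, and a number $a\ge0$ with $a+A(u)<1$, such that $u$ maximizes $V-G(a+A)$ among maps uniformly close to $u$.*

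The number $a$ is the energy lost in a weak limit. We will not need to know where it goes.

*Proof.* The supremum $m$ of $V-G(A)$ over $W^{1,2}(S^2,N)$ is positive and finite. A smooth map $w$ can be reparametrized, preserving orientation, so that its energy is arbitrarily close to its area. To do so, uniformize the metric $w^*g_N+\tau g_{S^2}$ and let $\tau\to0$.

By (T1) there are therefore smooth maps $u_j$ with $V(u_j)-G(E(u_j))\to m$. Since $|V|\le CE$ and $G(s)\to\infty$ as $s\to1$, we may assume
$$E(u_j)\to s<1,\qquad V(u_j)\to v=m+G(s)>0 .$$

*Step 1: a nonconstant limit.* Regard $u_j$ as a map on $\mathbb R^2$ by stereographic projection. The coefficients of $\omega$ are Lipschitz, so (T2) gives
$$V(u_j)\le C[u_j]_{\rm BMO}\,E(u_j).$$
Thus $u_j$ has mean oscillation at least a fixed positive constant on some disc. After a translation and a dilation, this is the unit disc.

By Rellich's theorem, a subsequence converges weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere to a nonconstant $u\in W^{1,2}(S^2,N)$. Put $z_j=u_j-u$. Weak convergence gives
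$$E(z_j)\to a:=s-E(u).$$

*Step 2: grafting a competitor into the sequence.* Fix $\rho>0$ such that $\Pi$ is smooth near the closed $\rho$-neighbourhood of $N$. Let $w\in W^{1,2}(S^2,N)$ satisfy $\|w-u\|_\infty\le\rho$, and let $0<\eta<\rho$.

Choose a smooth $\alpha:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\eta/2]$ and to $0$ on $[\eta,\infty)$. The map $S(z)=(1-\eta/|z|)_+\,z$ is $1$-Lipschitz on $\mathbb R^k$, and $|S(z)-z|\le\eta$. Define maps in $W^{1,2}(S^2,N)$ by
$$\hat u_j=\Pi\big(u+S(z_j)\big),\qquad w_j=\Pi\big(u+S(z_j)+\alpha(|z_j|)(w-u)\big).$$
Divide $S^2$ into three sets. The measures of the last two tend to zero.

* On $\{|z_j|\le\eta/2\}$ we have $w_j=w$ and $\hat u_j=u$.

* On $\{\eta/2<|z_j|<\eta\}$ we have $S(z_j)=0$ and $\hat u_j=u$. Put $b=|du|+|dw|\in L^2$. The term of $dw_j$ containing $\alpha'$ has rank at most one and norm at most $C_\eta|dz_j|$. The other terms are bounded by $Cb$. Hence the area density of $w_j$ is at most $C_\eta\, b\,(b+|dz_j|)$. By Cauchy–Schwarz, its integral over this set tends to zero.

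* On $\{|z_j|\ge\eta\}$ we have $w_j=\hat u_j$ and $|dw_j|\le(1+C\eta)(|du|+|dz_j|)$. So the area of $w_j$ on this set is at most $a+C\eta+o(1)$.

Consequently, as $j\to\infty$,
$$A(w_j)\le A(w)+a+C\eta+o(1),\qquad V(w_j)=V(\hat u_j)+V(w)-V(u)+o(1).$$
Also $|\hat u_j-u_j|\le2\eta$. Stokes' theorem for the linear homotopy in $\mathbb R^k$, extended to $W^{1,2}$ maps by mollification, gives
$$|V(\hat u_j)-V(u_j)|\le C\eta\,\big(E(\hat u_j)+E(u_j)\big)\le C\eta .$$

Insert these estimates into $V(w_j)-G(A(w_j))\le m=v-G(s)$. Letting $j\to\infty$ and then $\eta\to0$ gives
$$V(w)-G(a+A(w))\le V(u)-G(a+E(u)). \tag{3}$$

*Step 3: regularity.* Taking $w=u$ in (3) gives $A(u)=E(u)$, so $u$ is weakly conformal. Since $A\le E$, (3) also shows that $u$ locally maximizes $V-G(a+E)$. Taking $w=\Pi(u+t\xi)$ with $\xi$ smooth, we see that $u$ is critical for $E-V/G'(s)$; here $s\ge E(u)>0$. Now apply (T3). ∎

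### 2.4. Closing up the manifold

**Lemma 2.** *There is a closed, connected, oriented three-manifold $(N,\bar g)$ containing an isometric copy of $\bar B$, with smooth functions $f:N\to\mathbb R$ and $\phi:N\to[-1,1]$, such that*
$$\operatorname{Ric}-\nabla^2f\ge(\varepsilon R-\sigma)\bar g,\qquad |\nabla f|,\ |\Delta f|,\ |\nabla\phi|\le\sigma,\qquad \phi|_B=1,\qquad\int_N\phi=0 .$$
*All quantities here refer to $\bar g$.*

*Proof.* Take $r$ large, with $\bar B\subset B_r(o)$, and take $\zeta$ from (T4). Let $N$ be the double of a compact connected smooth domain whose interior contains $\bar B_{2r}(o)$. Since $M$ is noncompact, this domain has nonempty boundary, so $N$ is connected. This is the only use of noncompactness.

Let $g'$ be any metric on $N$ equal to $g$ on one copy of $B_{2r}(o)$, and extend $\zeta$ from that copy by zero. For $0<c<1$ put
$$\chi=c+(1-c)\zeta,\qquad \bar g=\chi^{-2}g',\qquad f=\log\chi .$$
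Uniformly in $c$,
$$|df|_{\bar g}=|d\chi|_{g'}=O(r^{-1}),\qquad \Delta_{\bar g}f=\chi\Delta_{g'}\chi-2|d\chi|^2_{g'}=O(r^{-2}).$$
Since $g'=e^{2f}\bar g$, the conformal change formulas read, with right sides computed in $\bar g$,
$$\operatorname{Ric}_{g'}=\operatorname{Ric}-\nabla^2f+df\otimes df-(\Delta f+|df|^2)\bar g,\qquad R_{g'}\,g'=(R-4\Delta f-2|df|^2)\bar g .$$
For $r$ large, the pinching of $g$ therefore gives the curvature inequality on $B_{2r}(o)$, for every $c$. Off the support of $\zeta$, the function $f$ is constant and the curvature of $\bar g$ is $O(c^2)$. So, with $r$ fixed, the inequality holds there too for small $c$.

Finally put $\phi=\zeta-\mu(1-\zeta)$, where $\mu=\int\zeta\big/\int(1-\zeta)$ and both integrals use $\bar g$. Then $\int\phi=0$. Since $\zeta\chi^{-3}\le c^{-2}$, the numerator is $O(c^{-2})$. The denominator is at least $c^{-3}\operatorname{vol}_{g'}\{\zeta=0\}$. Thus $\mu\le1$ for small $c$. It follows that $|\phi|\le1$ and $|d\phi|_{\bar g}\le2|d\zeta|_{g'}$, which is at most $\sigma$ if $r$ was chosen large. ∎

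### 2.5. The contradiction

We now work in $(N,\bar g)$. Since $N$ is connected and $\int\phi=0$, there is a 2-form $\omega$ with $d\omega=\phi\,d\mathrm{vol}$. The sphere $\partial B$ has $V=|B|$, so by (2) we can apply Lemma 1. Let $u$ and $a$ be the result, and put
$$s=a+A(u)\in(0,1),\qquad x=s^\sigma\ge\sqrt s .$$
Write $G'$ and $G''$ for the derivatives of $G$ at $s$. By definition,
$$\frac{s}{G'^2}=16\pi(1-x)^2,\qquad \frac{sG''}{G'}=\frac12+\frac{\sigma x}{1-x}. \tag{4}$$

Let $\Sigma$ be $S^2$ minus the zeros of $du$, with the induced metric. Its area is at most $s$. Let $\nu$ be its oriented unit normal, $\mathrm{II}$ its second fundamental form, and $H=\operatorname{div}_\Sigma\nu$. All integrals below are over $\Sigma$. Put $I=\int\operatorname{Ric}(\nu,\nu)$.

**Maximality bounds $I$ from above.** For $\psi\in C_c^\infty(\Sigma)$, the variation $\exp_u(t\psi\nu)$ has, at $t=0$,
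$$\dot A=\int H\psi,\qquad \ddot A=\int|\nabla\psi|^2+\big(H^2-|\mathrm{II}|^2-\operatorname{Ric}(\nu,\nu)\big)\psi^2,$$
$$\dot V=\int\phi\psi,\qquad \ddot V=\int(\partial_\nu\phi+H\phi)\psi^2 .$$
The first variation gives $H=\phi/G'$. By (4),
$$\int H^2\le16\pi(1-x)^2. \tag{5}$$
The second variation gives $\ddot V\le G'\ddot A+G''\dot A^2$. Since $|\mathrm{II}|^2\ge H^2/2$, this implies
$$\int\Big(\frac{H^2}2+\operatorname{Ric}(\nu,\nu)+\frac{\partial_\nu\phi}{G'}\Big)\psi^2\le\int|\nabla\psi|^2+\frac{G''}{G'}\Big(\int H\psi\Big)^2 .$$
The bracket on the left is bounded, and the Dirichlet integral is conformally invariant. So logarithmic cutoffs at the finitely many punctures allow us to take $\psi=1$. Using $(\int H)^2\le s\int H^2$, then (4) and (5), we get
$$I\le\frac{\sigma x}{1-x}\int H^2+\frac{\sigma s}{G'}\le(16\pi+8)\,\sigma x. \tag{6}$$

**Pinching bounds the scalar curvature by $I$.** On $\Sigma$ we have
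$$\nabla^2f(\nu,\nu)=\Delta f-\Delta_\Sigma f-H\partial_\nu f .$$
The term $\Delta_\Sigma f$ integrates to zero, because $u$ is conformal and $f\circ u$ is smooth on all of $S^2$. By (5), $\int|H|\le4\sqrt{\pi s}$. Lemma 2 therefore gives
$$\varepsilon\int R\le I+2\sigma s+\sigma\int|H|\le I+10\,\sigma x. \tag{7}$$

**Gauss–Bonnet.** By the Gauss equation, the curvature $K$ of $\Sigma$ is at most the bounded function
$$\bar K=\frac R2-\operatorname{Ric}(\nu,\nu)+\frac{H^2}4 .$$
Branch points only increase the total curvature, so $\int\bar K\ge4\pi$. To check this, write $u^*\bar g=\lambda g_{S^2}$ with $\lambda$ smooth. On $\Sigma$, for $\tau>0$,
$$\Delta_{S^2}\log(\lambda+\tau)\ge\frac{\lambda}{\lambda+\tau}\,\Delta_{S^2}\log\lambda\ge\frac{2\lambda}{\lambda+\tau}\,(1-\bar K\lambda).$$
Integrating over the round sphere and letting $\tau\to0$ gives the claim.

Combine this with (5), (7) and (6), in that order, noting that $\frac1{2\varepsilon}>1$:
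$$4\pi x\le4\pi-\frac14\int H^2\le\frac12\int R-I\le\Big(\frac1{2\varepsilon}-1\Big)I+\frac{5\sigma x}{\varepsilon}\le\frac{(8\pi+9)\sigma x}{\varepsilon}=\Big(2\pi+\frac94\Big)x .$$
This is impossible, since $x>0$. Theorem A is proved. ∎

## 3. Proof of Theorem B

Besides comparison geometry and linear parabolic theory, we use the following standard local facts.

**(S1)** *Volume convergence* [Co]. For each $\eta>0$ there is $\theta(n,\eta)>0$ with this property. Suppose that $B(x,r/\theta)$ is relatively compact, has $\operatorname{Ric}\ge-\theta^3r^{-2}$, and is $\theta r$-close to $\mathbb B_{r/\theta}$ in the pointed Gromov–Hausdorff sense. Then $|B(x,r)|\ge(1-\eta)|\mathbb B_r|$.

**(S2)** *Compactness* [H2], with the Cheeger–Gromov–Taylor injectivity estimate. Consider pointed Ricci flows whose curvature is uniformly bounded on each compact time interval. Suppose that, at time $1$, the balls about the base points are relatively compact up to radii tending to infinity, and the unit balls have volume bounded below. Then a subsequence converges smoothly to a complete flow.

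**(S3)** *Distance distortion* [H3, §17]. Under Ricci flow, if $|\mathrm{Rm}|\le K$ along the minimizing geodesics between two points, then their distance satisfies $\partial_td_{g(t)}\ge-C(n)\sqrt K$.

**(S4)** *DeTurck's trick* [H3, §6]. If $g(t)$ is a Ricci flow and diffeomorphisms $F(t)$ onto open subsets of $\mathbb R^n$ solve $\partial_tF=\Delta_{g(t)}F$, then $\tilde g=F_*g$ solves the $\delta$-Ricci–DeTurck flow. This equation has the form
$$(\partial_t-\Delta)\tilde g=\partial_a\big((\tilde g^{ab}-\delta^{ab})\partial_b\tilde g\big)+\tilde g^{-1}*\tilde g^{-1}*\partial\tilde g*\partial\tilde g. \tag{8}$$

We may assume that $\beta$ is small, depending on $n$, and that $\varepsilon_0\le1/10$. Write $B_r=B_d(x_0,r)$. A parabolic rescaling by a large factor preserves the hypotheses, so we may assume that $D$ is defined on $B_{100}\Subset U$. We prove the conclusions with $r_0=1$; scaling back gives $r_0<1$.

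All times below are small. By (1), any two points of $B_{20}$ are joined by a minimizing $g_i(t)$-geodesic, and all such geodesics lie in $B_{80}$.

### Step 1. The heat flow of the chart

Choose a smooth domain $\Omega_i\subset M_i$ with $B_{10}\subset\Omega_i\Subset B_{20}$. For $s>0$, let $F_i^s$ solve the $g_i(t)$-heat equation on $\Omega_i$ for $t>s$, with initial and boundary values $D$.

Fix $x\in\Omega_i$ and put $\rho=d_{g_i(t)}(x,\cdot)$. Laplacian comparison and (S3) give $\Delta\rho^2\le C$ and $\partial_t\rho\ge-C/\sqrt t$ in the barrier sense. Hence, for $C'$ large,
$$2\sqrt{\rho^2+t}+C'\sqrt t$$
is a supersolution. By (1), it also dominates $|D-D(x)|$. The maximum principle shows that it dominates $|F_i^s-D(x)|$.

Evaluating at $x$ gives $|F_i^s(x,t)-D(x)|\le C\sqrt t$. By interior estimates we can let $s\to0$ along a subsequence. This gives $F_i$ on $B_{10}$ satisfying (i).

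### Step 2. All blow-ups are flat

*Claim.* If $x_j\in B_{80}$ and $t_j\to0$, then a subsequence of $(M_i,t_j^{-1}g_i(t_jt),x_j)$ converges smoothly to static $\mathbb R^n$ for $t>0$.

We may assume $x_j\to x$. Let $\eta>0$. The tangent cones at $x$ are Euclidean. So (1) and (S1) give an arbitrarily small $r>0$ such that, for each fixed $t>0$ and all large $j$,
$$|B_{g_i(t_jt)}(x_j,r)|\ge(1-\eta)|\mathbb B_r| .$$
By Bishop–Gromov, the same holds with $2\eta$ in place of $\eta$ at all smaller radii.

Thus (S2) applies. The limit has $\operatorname{Ric}\ge0$. Since $\eta$ was arbitrary, its balls about the base point have at least Euclidean volume at every time. The equality case of Bishop–Gromov proves the claim.

The claim implies $t\sup_{B_{80}}|\mathrm{Rm}(g_i(t))|\to0$ as $t\to0$. Integrating (S3) now improves (1) to
$$d-o(\sqrt t)\le d_{g_i(t)}\le e^td\qquad\text{on }B_{20}. \tag{9}$$

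### Step 3. The two gauges have the same blow-up

Let $x_j\in B_9$ and $t_j\to0$. We pass to subsequences freely. Let $\Phi_{ij}$ be embeddings of larger and larger Euclidean balls into $M_i$ that realize the convergence in Step 2, with $\Phi_{ij}(0)=x_j$. By (9),
$$t_j^{-1/2}\,d\big(\Phi_{ij}(y),\Phi_{ij}(y')\big)\to|y-y'|$$
locally uniformly. So $\Phi_{2j}^{-1}\circ\Phi_{1j}$ converges locally uniformly to an orthogonal map. After rotating $\Phi_{2j}$, this map is the identity.

By Arzelà–Ascoli, the maps $t_j^{-1/2}(D\circ\Phi_{ij}-D(x_j))$ then converge locally uniformly to a $(1+\varepsilon_0)$-bi-Lipschitz map $f:\mathbb R^n\to\mathbb R^n$. It is the same map for $i=1$ and $i=2$.

By (i) and interior estimates, the rescaled maps $F_i$ converge smoothly for $t>0$. Each limit solves the Euclidean heat equation and lies within $C\sqrt t$ of $f$. Solutions of linear growth are determined by their initial values. Therefore
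$$t_j^{-1/2}\big(F_i(\Phi_{ij}(\cdot),t_j)-D(x_j)\big)\longrightarrow P:=e^{\Delta}f\quad\text{in }C^\infty_{\rm loc},\qquad i=1,2. \tag{10}$$

Choose $\varepsilon_0(n,\beta)$ so small that, for every $(1+\varepsilon_0)$-bi-Lipschitz $f$, the singular values of $d(e^\Delta f)$ lie everywhere in $[(1+\beta)^{-1/4},(1+\beta)^{1/4}]$. To see that this is possible, translate so that the point in question is $0$ and $f(0)=0$. As $\varepsilon_0\to0$, such maps subconverge to an orthogonal map, with uniform linear growth. The heat kernel formula shows that $d(e^\Delta f)(0)$ converges to that map.

With this choice, Hadamard's global inverse function theorem shows that $P$ is a diffeomorphism of $\mathbb R^n$.

### Step 4. Proof of (ii)

Every sequence $(x_j,t_j)$ as above has a subsequence satisfying (10). Arguing by contradiction, we conclude that for small $t$ the singular values of $dF_i(t)$ on $B_9$ lie in $[(1+\beta)^{-1/2},(1+\beta)^{1/2}]$.

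Next suppose that $F_i(x_j,t_j)=F_l(y_j,t_j)$, where $x_j,y_j\in B_9$, $i,l\in\{1,2\}$ and $t_j\to0$. By (i), $d(x_j,y_j)\le C\sqrt{t_j}$. So the points $\Phi_{lj}^{-1}(y_j)$ stay bounded. By (10) and the injectivity of $P$, they tend to $0$. There are two consequences.

* If $l=i$, the $C^1$ convergence in (10) forces $y_j=x_j$ for large $j$. Hence $F_i(t)$ is injective on $B_9$ for small $t$, and $\tilde g_i(t)$ is defined.
* If $l\ne i$, the values of $\tilde g_1(t_j)$ and $\tilde g_2(t_j)$ at the common image point have the same limit, namely $P_*\delta$ at $P(0)$.

For small $t$ we have $|F_i(t)|>8$ on $\partial B_9$ and $|F_i(x_0,t)|<1$. So $F_i(t)(B_9)\cap\mathbb B_8$ is nonempty, open and closed in $\mathbb B_8$. It is therefore all of $\mathbb B_8$. The second consequence above and the smooth convergence in (10) now give
$$\lim_{t\to0}\ \sup_{\mathbb B_4}|\tilde g_1(t)-\tilde g_2(t)|=0,\qquad \sup_{\mathbb B_4}|\partial^k\tilde g_i(t)|\le C_kt^{-k/2}. \tag{11}$$

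Minimizing geodesics between points of $B_2$ lie in $B_9$, and segments between points of $F_i(t)(B_2)$ lie in $\mathbb B_8$. Thus $F_i(t)$ is $(1+\beta)$-bi-Lipschitz on $B_2$ and carries $d_{g_i(t)}$ to $d_{\tilde g_i(t)}$ there.

For $z\in\mathbb B_1$, (i) gives $F_i(t)^{-1}(z)\in B_2$ and $|D(F_i(t)^{-1}(z))-z|\le C\sqrt t$. Hence $z\in D(\bar B_2)$, and $F_i(t)^{-1}\to D^{-1}$ uniformly on $\mathbb B_1$. By (1), $d_{\tilde g_i(t)}\to D_*d$ uniformly there. Together with (S4), this proves (ii).

### Step 5. Exponential decay

In this step $C$ depends only on $n$. Put
$$h=\tilde g_1-\tilde g_2,\qquad q=(\tilde g_1-\delta,\ \tilde g_2-\delta),\qquad p=|\partial q|,\qquad w=1+|q|^2/\beta .$$
Then $|q|\le C\beta$, $1\le w\le C$ and $|\partial w|\le Cp$. By (8),
$$(\partial_t-\Delta)q=\operatorname{div}X_0+Y_0,\qquad |X_0|\le C\beta p,\quad|Y_0|\le Cp^2,$$
$$(\partial_t-\Delta)h=\operatorname{div}X+Y,\qquad |X|\le C(\beta|\partial h|+p|h|),\quad|Y|\le C(p|\partial h|+p^2|h|).$$

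Let $\psi\ge0$ be a time-independent Lipschitz function vanishing outside $\mathbb B_4$. Put
$$\mathcal E(t)=\int\psi^2w|h|^2,\qquad a_1=\psi|\partial h|,\quad a_2=\psi p|h|,\quad a_3=|\partial\psi||h| .$$
Integration by parts gives
$$\int\psi^2w\,h\cdot\partial_th\le\int-(1-C\beta)a_1^2+C(a_1+a_2)(a_2+a_3),$$
$$\beta^{-1}\int\psi^2|h|^2\,q\cdot\partial_tq\le\int-\beta^{-1}a_2^2+C(a_1+a_2)(a_2+a_3).$$
The left sides add up to $\mathcal E'/2$. For $\beta$ small depending on $n$, Young's inequality therefore yields
$$\mathcal E'\le C\int|\partial\psi|^2|h|^2 .$$

Take $\psi(z)=(e^{\lambda(4-|z|)}-1)_+$ with $\lambda\ge1$. Then $|\partial\psi|\le\lambda(\psi+1)$ on $\mathbb B_4$, so $\mathcal E'\le C\lambda^2(\mathcal E+1)$. By (11), $\mathcal E(t)\to0$ as $t\to0$. Hence $\mathcal E(t)\le e^{C\lambda^2t}$. Since $\psi\ge e^\lambda$ on $\mathbb B_2$,
$$\int_{\mathbb B_2}|h(t)|^2\le e^{C\lambda^2t-2\lambda}.$$
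For $t\le1/C$, the choice $\lambda=1/(Ct)$ makes the right side $e^{-1/(Ct)}$.

Finally let $m=k+n$. Sobolev embedding, interpolation and (11) give, with all norms taken on $\mathbb B_2$,
$$\|h\|_{C^k}\le C_k\|h\|_{H^m}\le C_k\|h\|_{L^2}^{1/2}\|h\|_{H^{2m}}^{1/2}\le C_k\,t^{-m/2}e^{-1/(4Ct)}\le C_k\,e^{-1/(8Ct)} .$$
This proves (iii), and with it Theorem B. ∎

## References

[BC] H. Brezis, J.-M. Coron, *Convergence of solutions of H-systems or how to blow bubbles*, Arch. Rational Mech. Anal. 89 (1985).

[BLOP] L. Benatti, A. León Quirós, F. Oronzio, A. Pluda, *Nonlinear potential theory and Ricci-pinched 3-manifolds*, arXiv:2412.20281.

[BMOP] L. Benatti, C. Mantegazza, F. Oronzio, A. Pluda, *A note on Ricci-pinched three-manifolds*, arXiv:2409.05078.

[BP] C. Bavard, P. Pansu, *Sur le volume minimal de $\mathbb R^2$*, Ann. Sci. École Norm. Sup. 19 (1986).

[Br] H. Bray, *The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature*, thesis, Stanford, 1997.

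[CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[ChZ] B.-L. Chen, X.-P. Zhu, *Complete Riemannian manifolds with pointwise pinched curvature*, Invent. Math. 140 (2000).

[CLMS] R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, *Compensated compactness and Hardy spaces*, J. Math. Pures Appl. 72 (1993).

[Co] T. Colding, *Ricci curvature and volume convergence*, Ann. of Math. 145 (1997).

[CXZ] Z. Chen, G. Xu, S. Zhang, *Integrals and rigidity on manifolds with nonnegative Ricci curvature*, arXiv:2602.10393.

[CZ] D. R. Cheng, X. Zhou, *Existence of constant mean curvature 2-spheres in Riemannian 3-spheres*, arXiv:2012.13379.

[Da] E. B. Davies, *Heat kernel bounds, conservation of probability and the Feller property*, J. Anal. Math. 58 (1992).

[DLSST] A. Deruelle, M.-C. Lee, F. Schulze, M. Simon, P. Topping, *PIC1 pinched manifolds are flat or compact*, arXiv:2603.22086.

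[DSS] A. Deruelle, F. Schulze, M. Simon, *Initial stability estimates for Ricci flow and three dimensional Ricci-pinched manifolds*, arXiv:2203.15313.

[DSS0] A. Deruelle, F. Schulze, M. Simon, *On the regularity of Ricci flows coming out of metric spaces*, J. Eur. Math. Soc. 24 (2022).

[DSS2] A. Deruelle, F. Schulze, M. Simon, *On the Hamilton–Lott conjecture in higher dimensions*, arXiv:2403.00708.

[Fl] L. Flower, *On the uniqueness of Ricci flows from certain Alexandrov spaces*, arXiv:2610.03129.

[H1] R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17 (1982).

[H2] R. Hamilton, *A compactness property for solutions of the Ricci flow*, Amer. J. Math. 117 (1995).

[H3] R. Hamilton, *The formation of singularities in the Ricci flow*, Surveys in Differential Geometry II (1995).

[HK] G. Huisken, T. Koerber, *Inverse mean curvature flow and Ricci-pinched three-manifolds*, arXiv:2305.04702.

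[Ho] R. Hochard, *Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below*, arXiv:1603.08726.

[HW] P. Hartman, A. Wintner, *On the local behavior of solutions of non-parabolic partial differential equations*, Amer. J. Math. 75 (1953).

[Lo] J. Lott, *On 3-manifolds with pointwise pinched nonnegative Ricci curvature*, arXiv:1908.04715.

[LT] M.-C. Lee, P. Topping, *Three-manifolds with non-negatively pinched Ricci curvature*, arXiv:2204.00504.

[Ri] T. Rivière, *Conservation laws for conformally invariant variational problems*, Invent. Math. 168 (2007).

[SU] R. Schoen, K. Uhlenbeck, *Boundary regularity and the Dirichlet problem for harmonic maps*, J. Differential Geom. 18 (1983).

[We] H. Wente, *A general existence theorem for surfaces of constant mean curvature*, Math. Z. 120 (1971).
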